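\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\Om}{\Omega}
\newcommand{\vf}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{The critical angle for generic backward uniqueness\\ and for null controllability of heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Escauriaza found a nonzero bounded solution of the heat equation which vanishes at a finite time, in every cone narrower than $90^\circ$. We show that this phenomenon is unstable, and we compute the angle $\theta_*\approx43.1^\circ$ below which it becomes stable. For generic lower order terms, and in particular after adding a suitable arbitrarily small Schwartz potential, backward uniqueness without boundary conditions holds in every domain containing a circular cone wider than $\theta_*$. If the widest circular cone in a convex domain is narrower than $\theta_*$, then all data with fast Gaussian decay can be steered to zero from the boundary, whatever the bounded coefficients or the Lipschitz nonlinearity. The angle is the same in all dimensions $n\ge2$.
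\end{abstract}

\section{Introduction}

Let $n\ge2$, let $b=(b_1,\dots,b_n)$ and $c$ be real, bounded and measurable on $\R^n\times\R$, and let $\Om\subset\R^n$ be a domain (a connected open set). We study the equation
\begin{equation}\label{eq}
u_t-\Delta u+b\cdot\nabla u+cu=0 .
\end{equation}
The pair $(b,c)$ will be said to have {\it backward uniqueness in $\Om$} when the following is true.

\smallskip\noindent
(BU)\quad{\sl For all $T_0<T$, zero is the only bounded solution of \eqref{eq} in $\Om\times(T_0,T)$ which vanishes at time $T$.}
\smallskip

\noindent
Nothing is prescribed on $\partial\Om$. Thus (BU) says that no boundary control can bring a nonzero state of the system \eqref{eq} exactly to rest. Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved (BU) in a half-space for all $b,c$, and used it in their regularity theorem for the Navier--Stokes equations. In bounded domains (BU) always fails \cite{FI}. The transition takes place in the family of cones
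$$
\OO_\theta=\{x=(x_1,x')\in\R\times\R^{n-1}:\ x_1>|x|\cos(\theta/2)\}.
$$

Li and \v Sver\'ak \cite{LS} proved that every pair $(b,c)$ has (BU) in $\OO_\theta$ if $\theta>2\arccos(1/\sqrt3)$, and suggested that this should persist down to $90^\circ$. Wu and Wang \cite{WW} reached $99^\circ$, and R\"uland \cite{R} reached about $95^\circ$ in the plane. The value $90^\circ$ comes from an example of Escauriaza, presented in \cite{LS}: the Appell transform of the harmonic function $\Re\exp(-(x_1+ix_2)^\alpha)$, $\alpha>2$, violates (BU) for $b=0$, $c=0$ in cones narrower than a right angle. Gurarii and Matsaev \cite{GM} had announced that $90^\circ$ is the threshold for this particular equation.

Below $90^\circ$ the picture has therefore rested on an explicit formula for one equation. From the viewpoint of control theory one wants to know whether narrow cones are controllable for other equations as well, and which states can be controlled. We answer this for convex domains, apart from the borderline case. It turns out that the heat equation itself is exceptional, and that for a typical equation the threshold is
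\begin{equation}\label{thetastar}
\theta_*=2\int_0^{\pi/2}\frac{\sin^2\chi\;d\chi}{1+\sin^2\chi+(1+\sin^2\chi)^{-1/2}\cos\chi}\ \approx\ 43.1^\circ .
\end{equation}

Define the {\it aperture} $\theta(\Om)$ as the supremum of those $\theta\le\pi$ for which $\Om$ contains a congruent copy of $\OO_\theta$ (zero if there are none). Let $\mathcal X$ be the Banach space of bounded, uniformly continuous pairs $(b,c)$ on $\R^{n+1}$. We write $C_b^\infty$ for the functions which are bounded together with each of their derivatives, and $\mathcal S$ for the real Schwartz space on $\R^{n+1}$.

\begin{theorem}\label{thmBU}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that each $(b,c)\in\mathcal G$ has {\rm(BU)} in every domain $\Om$ with $\theta(\Om)>\theta_*$. Moreover, for any $b,c\in C_b^\infty$, the potentials $w\in\mathcal S$ with $(b,c+w)\in\mathcal G$ form a dense $G_\delta$ subset of $\mathcal S$.
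\end{theorem}

For instance, the equation $u_t=\Delta u$ has nonzero null controllable states in a cone of opening $45^\circ$, while $u_t=\Delta u-wu$ has none for most small $w\in\mathcal S$. The second theorem shows that $\theta_*$ cannot be lowered. A slab is the region between two parallel hyperplanes.

\begin{theorem}\label{thmNC}
Let $\Om$ be a convex domain, not contained in a slab, with $\theta(\Om)<\theta_*$. For all $T,L>0$ there is $K$ with the following property. Let $G(x,t,u,p)$ be measurable, with $G(x,t,0,0)=0$ and
$$|G(x,t,u,p)-G(x,t,\bar u,\bar p)|\le L(|u-\bar u|+|p-\bar p|).$$
If $e^{K|x|^2}u_0\in L^\infty(\Om)$, then there is a bounded solution of
$$
u_t-\Delta u=G(x,t,u,\nabla u)\ \ \mbox{in }\Om\times(0,T),\qquad u(\cdot,0)=u_0,\quad u(\cdot,T)=0 .
$$
\end{theorem}

Taking $G=-b\cdot p-cu$, we obtain a dichotomy.

\begin{corollary}
For a convex domain $\Om$, not contained in a slab, with $\theta(\Om)\ne\theta_*$, the following are equivalent: {\rm(i)} some bounded pair $(b,c)$ has {\rm(BU)} in $\Om$; {\rm(ii)} a generic pair in $\mathcal X$ has {\rm(BU)} in $\Om$; {\rm(iii)} $\theta(\Om)>\theta_*$.
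\end{corollary}

For example, the orthant $(0,\infty)^n$ has aperture $2\arcsin(n^{-1/2})$. It has generic backward uniqueness for $n\le7$, and Theorem~\ref{thmNC} applies to it for $n\ge8$.

Earlier work on control in unbounded domains includes the negative results of Micu and Zuazua \cite{MZ} for the half-space, and Miller's necessary condition \cite{M}, which excludes control of all $L^2$ data when there are large uncontrolled regions. Positive results were obtained for product domains such as slabs \cite{M}, for domains admitting a suitable Carleman weight \cite{GT}, and for weighted data in one dimension \cite{CMV}.

The origin of $\theta_*$ is the following. The Carleman inequalities of \cite{LS,WW,R} use weights $e^{\Lambda(t)\vf(x)}$. As explained in \cite{R}, they require $D^2\vf(\nu,\nu)+D^2\vf(\xi,\xi)\ge0$ for {\it every} unit vector $\xi$, where $\nu=\nabla\vf/|\nabla\vf|$. We show that for generic coefficients {\it one} good direction $\xi$ at each point is enough. The relevant quantity is then
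$$
\MM\vf=D^2\vf(\nu,\nu)+\lambda_{\max}(D^2\vf).
$$
Where $\MM\vf>0$, there are wave packets which nearly solve the adjoint equation and touch the weight from below. A random sum of such packets becomes an exact real solution after a very small change of the potential (Proposition~\ref{propTest}), and this solution replaces the Carleman inequality. The packets are modelled on H\"ormander's construction for non-solvable operators \cite[Chapter VI]{H}. The idea of absorbing the error in a potential comes from counterexamples to unique continuation, such as those of \cite{A,AB}; here it serves to prove uniqueness. Where $\MM\vf<0$, the adjoint operator satisfies a Carleman inequality with the reciprocal weight (Proposition~\ref{propCarl}), and controls are obtained by duality as in \cite{FI}. The angle $\theta_*$ is determined by the solution of $\MM\vf=0$ which is homogeneous of degree two.

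We do not settle the case $\theta(\Om)=\theta_*$. Nor do we decide the question of \cite{LS} about the smallest angle for which {\it every} bounded pair has (BU).

Throughout, $\kappa$ and $C$ denote small and large positive constants which may change from line to line and never depend on the large parameter $a$. Solutions belong to $W^{2,1}_{2,\rm loc}$, and we use the local parabolic estimates of \cite{Lieb} freely.

\section{Backward uniqueness}

We need two known facts, stated here for forward time. The first is Lemma~2.2 of \cite{LS}, which goes back to \cite{ESS}. The second follows from Theorem~4.1 of \cite{ESS}.

\begin{lemma}[\cite{LS,ESS}]\label{lemKnown}
Let $u$ be a bounded solution of \eqref{eq} in $\Om\times(T_0,T)$.

{\rm(i)} If $u(\cdot,T)=0$, there are $\beta,\gamma,C>0$ such that $|u(x,t)|\le Ce^{-\beta R^2/(T-t)}$ whenever $R>2$, $B_R(x)\subset\Om$ and $0<T-t<\gamma$.

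{\rm(ii)} If $u=0$ in $\Om'\times I$, where $\Om'\subset\Om$ is open and nonempty and $I$ is an open interval, then $u=0$ in $\Om\times I$.
\end{lemma}

The weights for both theorems are supplied by the next lemma, proved in Section~\ref{secWeights}.

\begin{lemma}\label{lemWeights}
{\rm(i)} Let $\theta_*<\theta<\pi$. There are $\delta\in(0,\theta)$, $\alpha\in(1,2)$ and $\vf\in C^\infty(\R^n\setminus\{0\})$, homogeneous of degree $\alpha$, such that $\vf>0$ in $\OO_\delta$, $\vf=0$ on $\partial\OO_\delta$, and
$$\nabla\vf\ne0,\qquad\MM\vf>0\qquad\mbox{in }\overline{\OO}_\delta\setminus\{0\}.$$

{\rm(ii)} Let $0<\theta<\theta_*$. There are $\ep>0$ and a smooth function $\vf_0$ on the plane sector $\{x_1>0,\ -\ep x_1\le x_2\le x_1\tan(\theta/2)\}$, homogeneous of degree $2$, such that
$$\vf_0>0,\qquad\partial_2\vf_0<0,\qquad\MM\vf_0<0 .$$
\end{lemma}

Take $\delta,\alpha,\vf$ as in (i), and fix $N\ge1$. For large $a$ put
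\begin{equation}\label{phi}
\phi(x,t)=a^{1+Nt}\vf(x),\qquad\mu=N\log a,\qquad R=a^{(2+N)/(2-\alpha)},
\end{equation}
so that $\phi_t=\mu\phi$, and introduce the compact set
$$
D=\{(x,t):\ x\in\OO_\delta,\ |x|\le R,\ 0\le t\le2,\ \phi(x,t)\ge a\}.
$$
A smooth function $F$ depending on $a$ is called {\it moderate} if for each $j$ there is $C_j$ such that $\|F\|_{C^j}\le a^{C_j}$ for large $a$. It is called {\it negligible} if $\|F\|_{C^j}=O(a^{-M})$ for all $j$ and $M$. We write
$$Pv=v_t+\Delta v+\dv(bv)-cv,$$
so that $-P$ is the formal adjoint of the operator in \eqref{eq}. Our main tool is the following proposition, proved in Section~\ref{secTest}.

\begin{proposition}\label{propTest}
Let $b,c\in C_b^\infty$. Let $g_a$ be real, smooth and supported in $D$, with $e^{-\phi}g_a$ negligible. For large $a$ there are real $v,w\in C_0^\infty(\{x\ne0\})$, supported within distance $1$ of $D$, such that $e^{-\phi}v$ is moderate, $w$ is negligible, and
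$$Pv-wv=g_a\qquad\mbox{in }D .$$
\end{proposition}

Let $\mathcal N(b,c)$ be the set of solutions of \eqref{eq} in $\OO_\delta\times(0,2)$ such that $|u|\le e^{-|x|^2}$ and $u=0$ for $t\ge1$. For real $g\in C_0^\infty(\OO_\delta\times(0,1))$ define
$$
E_g(b,c)=\sup\Big\{\Big|\int ug\,dx\,dt\Big|:\ u\in\mathcal N(b,c)\Big\}.
$$

\begin{lemma}\label{lemSmall}
The function $E_g$ is upper semicontinuous on $\mathcal X$. If $b,c\in C_b^\infty$, there are $w_a\to0$ in $\mathcal S$ with $E_g(b,c+w_a)\to0$.
\end{lemma}

\begin{proof}
Let $(b_j,c_j)\to(b,c)$ and $u_j\in\mathcal N(b_j,c_j)$. By interior estimates a subsequence of $u_j$ converges weakly in $W^{2,1}_{2,\rm loc}$, and the limit belongs to $\mathcal N(b,c)$. This proves the first assertion.

Let $t\ge t_1>0$ on $\supp g$, and choose $N\ge1$ with $Nt_1\ge2/(2-\alpha)$. Set
$$\lambda=\tfrac12\min_{\supp g}\phi\ge\kappa a^{1+Nt_1},\qquad g_a=e^\lambda g .$$
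For large $a$ we have $\supp g\subset D$, and $e^{-\phi}g_a$ is negligible. Take $v$ and $w=w_a$ from Proposition~\ref{propTest}. Since $w$ is negligible and supported in a ball of radius $a^C$, it tends to zero in $\mathcal S$.

In $\OO_\delta\times\R$ define the moderate cut-off function $\psi=\psi_0(\phi/a)\psi_1(t)\psi_2(|x|/R)$. Here $\psi_0=0$ on $(-\infty,2]$ and $\psi_0=1$ on $[3,\infty)$; $\psi_1\in C_0^\infty(0,2)$ equals $1$ on $[1/\mu,1]$; and $\psi_2=1$ on $[0,\frac12]$, $\psi_2=0$ on $[1,\infty)$. Then $\psi v$ is a test function in $\OO_\delta\times(0,2)$, supported in $D$, and $\psi=1$ on $\supp g$. For $u\in\mathcal N(b,c+w)$ we get
\begin{equation}\label{dual}
0=\int u\,(P-w)(\psi v)=e^\lambda\int ug+\int u\,[P,\psi]v .
\end{equation}
The last integrand is bounded by $a^Ce^{\phi-|x|^2}$. It vanishes unless $t\le1$ and one of the following holds:
\begin{itemize}
\item $\phi\le3a$;
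\item $t\le1/\mu$, in which case $\phi-|x|^2\le Ca|x|^\alpha-|x|^2\le Ca^{2/(2-\alpha)}$;
\item $|x|\ge R/2$, in which case $\phi\le Ca^{1+N}|x|^\alpha\le|x|^2$.
\end{itemize}
Since $|D|\le a^C$, identity \eqref{dual} gives
$$
E_g(b,c+w)\le a^C\exp\big(Ca^{2/(2-\alpha)}-\kappa a^{1+Nt_1}\big)\to0 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmBU}]
For $i=1,2,\dots$ let $\delta_i<\theta_*+1/i$ be given by Lemma~\ref{lemWeights}(i). Choose a countable set of functions $g\in C_0^\infty(\OO_{\delta_i}\times(0,1))$ which is dense in $L^1(\OO_{\delta_i}\times(0,1))$. Choose also a countable dense set of coordinate systems, obtained by rigid motions of space and translations of time. Let $\mathcal G$ be the intersection of the sets $\{E_g<1/j\}$ over all these $i$, $g$ and coordinate systems, and all $j\ge1$.

By Lemma~\ref{lemSmall} these sets are open in $\mathcal X$. They are dense, because $C_b^\infty$ pairs are dense. For $b,c\in C_b^\infty$ their preimages under $w\mapsto(b,c+w)$ are open and dense in $\mathcal S$, by the same lemma applied to $(b,c+w_0)$ with $w_0\in\mathcal S$ arbitrary. Baire's theorem gives both density statements.

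Now let $(b,c)\in\mathcal G$ and $\theta(\Om)>\theta_*$, and let $u$ be a bounded solution in $\Om\times(T_0,T)$ with $u(\cdot,T)=0$. Extended by zero for $t>T$, it is still a solution. Suppose $u\not\equiv0$, and let $T_1>T_0$ be the least time such that $u=0$ for $t\ge T_1$. Pick $i$ with $\delta_i<\theta(\Om)$. In one of our spatial coordinate systems, $\Om$ contains the ball of radius $3+\kappa|x|$ about every $x\in\OO_{\delta_i}$. By Lemma~\ref{lemKnown}(i), for some $\gamma\in(0,1)$,
$$|u|\le Ce^{-|x|^2}\qquad\mbox{in }\OO_{\delta_i}\times(T_1-\gamma,\infty).$$
We may take the origin of time in $(T_1-\gamma,T_1)$. Then $u/C\in\mathcal N(b,c)$, so $\int ug=0$ for all the chosen $g$. Thus $u=0$ in $\OO_{\delta_i}$ for $t>0$. By Lemma~\ref{lemKnown}(ii) the same is true in $\Om$, which contradicts the choice of $T_1$.
\end{proof}

\section{Null controllability}

Let $\Om$ be as in Theorem~\ref{thmNC}. By parabolic scaling we may take $T=1$. We first place $\Om$ inside a polyhedral cone circumscribed about a narrow circular cone.

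Let $\mathcal B$ be the set of unit vectors $\nu$ such that $\nu\cdot x$ is bounded below on $\Om$. The point $p$ of the closed convex hull of $\mathcal B$ nearest to the origin satisfies $\nu\cdot p\ge|p|^2$ for $\nu\in\mathcal B$. If $|p|\ge\sin(\theta_*/2)$, all these linear functions would be non-negative on the cone with axis $p$ and opening $\theta_*$. The convex set $\Om$ would then contain a translate of this cone, which is excluded. Hence there are finitely many $\nu_j\in\mathcal B$ whose convex hull has distance $\sin(\theta/2)$ from the origin, where $\theta<\theta_*$. We have $\theta>0$, since otherwise one of the functions $\nu_j\cdot x$ would be bounded on $\Om$.

Rotate so that the nearest point of this hull lies on the positive $x_1$-axis. Write it as a convex combination of the $\nu_j$, and discard those with zero coefficient. Then $\nu_j=(\sin\frac\theta2,-\omega_j\cos\frac\theta2)$, where the $\omega_j\in\R^{n-1}$ are unit vectors whose convex hull contains $0$. Consequently
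$$\rho(x')=\max_j\ \omega_j\cdot x'\ge0,$$
and $\rho(x')\le x_1\tan(\theta/2)+C$ in $\Om$. After a translation along the $x_1$-axis,
$$
\Om+B_2\subset\mathcal W=\{x:\ x_1>1,\ \rho(x')<x_1\tan(\theta/2)\}.
$$

With $\vf_0$ from Lemma~\ref{lemWeights}(ii), we use in this section and in Section~\ref{secCarl} the notation
$$
\vf(x)=\vf_0(x_1,\rho(x')),\qquad\Lambda(t)=\frac a{t^{2/3}(1-t)},\qquad\phi=\Lambda\vf,\qquad Q=\mathcal W\times(0,1).
$$
In $\mathcal W$ we have $\kappa x_1^2\le\vf\le Cx_1^2$ and $|\nabla\vf|\le Cx_1$. The next inequality is proved in Section~\ref{secCarl}.

\begin{proposition}\label{propCarl}
For all large $a$ and all $z\in C_0^\infty(Q)$,
\begin{equation}\label{carl}
\int_Qe^{-2\phi}\big(\Lambda^3x_1^2z^2+\Lambda|\nabla z|^2\big)\,dx\,dt\le C\int_Qe^{-2\phi}|z_t+\Delta z|^2\,dx\,dt .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmNC}]
Put $W=e^\phi\Lambda^{-3/2}x_1^{-1}$ and $Q_1=(\Om+B_1)\times(0,1)$. Unmarked norms are those of $L^2(Q)$. If $Wf\in L^2(Q)$, then by \eqref{carl} the functional $e^{-\phi}(z_t+\Delta z)\mapsto-\int fz$ has norm at most $C\|Wf\|$. The Riesz theorem gives $y=\mathcal Rf$, depending linearly on $f$, with
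$$y_t-\Delta y=f\ \ \mbox{in }Q,\qquad\|e^\phi y\|\le C\|Wf\| .$$
Since $y/(t(1-t))\in L^2(Q)$, the equation remains true when $y$ and $f$ are extended by zero to $\mathcal W\times\R$. In particular $y$ vanishes at $t=0$ and $t=1$.

Let $0\le\zeta\le1$ have compact support in $Q$, with $|\nabla\zeta|+t(1-t)|\zeta_t|\le C$. The function $V=\zeta W$ satisfies
$$
V\le a^{-3/2}e^\phi,\qquad|\nabla V|^2+|VV_t|\le Ce^{2\phi}\Big(\frac1\Lambda+\frac1{\Lambda^2t(1-t)}\Big)\le\frac Ca\,e^{2\phi}.
$$
Testing the equation with $V^2y$ therefore gives $\|V\nabla y\|^2\le Ca^{-1}\|Wf\|^2$. Letting $\zeta\to1$ in $Q_1$, we obtain
\begin{equation}\label{gain}
\big\|W(|y|+|\nabla y|)\big\|_{L^2(Q_1)}\le Ca^{-1/2}\|Wf\| .
\end{equation}
We fix $a$ so large that $CLa^{-1/2}\le1/2$.

Extend $u_0$ and $G$ by zero for $x\notin\Om$, and abbreviate $G[u]=G(x,t,u,\nabla u)$. Let $U$ be the energy solution of $U_t-\Delta U=G[U]$ in $\R^n\times(0,1)$ with initial value $u_0$. For $t_0>0$ the function $\Psi=|x|^2/(8(t+t_0))$ satisfies $\Psi_t+2|\nabla\Psi|^2=0$. Testing with $e^{2\Psi}U$ (first with $|x|$ truncated) and using Gronwall's inequality, we find
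$$
\int_0^1\!\!\int e^{2\Psi}(U^2+|\nabla U|^2)\,dx\,dt\le C\int e^{|x|^2/(4t_0)}u_0^2\,dx .
$$
For $t_0\le t\le2t_0\le\frac12$ we have $\phi\le Cat_0^{-2/3}|x|^2$ and $\Psi\ge|x|^2/(24t_0)$. Fix $t_0$ so small that $W\le e^\Psi$ for these $t$. Then fix $K$ so large that the last integral is finite for the admissible $u_0$.

Let $\eta(t)$ be smooth, equal to $1$ for $t\le t_0$ and to $0$ for $t\ge2t_0$, and define
$$
\mathcal F(f)=\mathbf 1_{Q_1}\big(G[\eta U+\mathcal Rf]-\eta G[U]-\eta'U\big).
$$
The function $\mathcal F(0)$ vanishes unless $t_0\le t\le2t_0$, so $W\mathcal F(0)\in L^2(Q)$. By \eqref{gain}, $\mathcal F$ is a contraction for the norm $\|Wf\|$. If $f$ is its fixed point, then $u=\eta U+\mathcal Rf$ solves $u_t-\Delta u=G[u]$ in $Q_1$, starts from $u_0$, and vanishes at $t=1$. Finally, $u\in L^2(Q_1)$, $u_0$ is bounded, and $|u_t-\Delta u|\le L(|u|+|\nabla u|)$. The local maximum estimate in the cylinders $B_1(x)\times(0,1)$, $x\in\Om$, shows that $u$ is bounded in $\Om\times(0,1)$.
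\end{proof}

\section{Proof of Lemma \ref{lemWeights}}\label{secWeights}

We begin in the plane, with polar coordinates $r,\vt$. Given $\alpha>1$ and a smooth function $h=h(\chi)$, let $\chi(\vt)$ and $q(\vt)>0$ solve
\begin{equation}\label{ode}
\chi'=\alpha+(\alpha-1)h\cos\chi,\qquad q'=(\alpha-1)hq\sin\chi .
\end{equation}
Put $f=\alpha^{-1}q\cos\chi$ and $\vf=r^\alpha f(\vt)$. Then $f'=-q\sin\chi$, and in the frame $(e_r,e_\vt)$ we have $\nabla\vf=r^{\alpha-1}q\,(\cos\chi,-\sin\chi)$ and
$$
D^2\vf=(\alpha-1)r^{\alpha-2}q\,H,\qquad
H=\begin{pmatrix}\cos\chi&-\sin\chi\\-\sin\chi&-\cos\chi-h\end{pmatrix}.
$$
Hence $\MM\vf$ has the sign of
$$m(\chi,h)=\cos\chi-h\sin^2\chi+\lambda_{\max}(H).$$
We have $m(0,h)\ge2$. For $0<\chi\le\pi/2$ the function $m$ is strictly decreasing in $h$, and we claim that it vanishes at
$$h_*(\chi)=\frac{\cos\chi+\lambda}{\sin^2\chi},\qquad\lambda=(1+\sin^2\chi)^{-1/2}.$$
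Indeed, for $h=h_*$,
$$
\det(\lambda I-H)=\lambda^2-1+h_*(\lambda-\cos\chi)=\lambda^2-1+\frac{\lambda^2-\cos^2\chi}{\sin^2\chi}=0,
$$
and the trace of $H$ is negative. So $\lambda_{\max}(H)=\lambda$, while $\cos\chi-h_*\sin^2\chi=-\lambda$. In this notation \eqref{thetastar} reads
\begin{equation}\label{theta2}
\frac{\theta_*}2=\int_0^{\pi/2}\frac{d\chi}{2+h_*(\chi)\cos\chi}.
\end{equation}

(i) By \eqref{theta2} and dominated convergence, we can choose a bounded smooth even $h$ with $0\le h<h_*$ on $(0,\pi/2]$, and then $\alpha\in(1,2)$, such that
$$\delta=2\int_0^{\pi/2}\frac{d\chi}{\alpha+(\alpha-1)h\cos\chi}<\theta .$$
Solve \eqref{ode} with $\chi(0)=0$, $q(0)=1$. Then $f$ is smooth and even, $\chi(\delta/2)=\pi/2$, and $\vf$ has the required properties for $|\vt|\le\delta/2$. In $\R^n$ we take $\vf=|x|^\alpha f(\vt)$, where $\vt$ is the angle between $x$ and the $x_1$-axis and $f$ has been cut off near $\vt=\pi$. The gradient of $\vf$ lies in a plane containing $x$ and the axis, and the restriction of $D^2\vf$ to this plane is the matrix computed above. Passing to $\R^n$ can only increase $\lambda_{\max}$, so $\MM\vf>0$.

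(ii) Take $\alpha=2$ and $h=h_*+\ep$. Solve \eqref{ode} starting from $\chi=\ep$, $q=1$ at $\vt=-\arctan\ep$. By \eqref{theta2}, the angle $\vt$ at which $\chi$ reaches $\pi/2-\ep$ tends to $\theta_*/2$ as $\ep\to0$. For small $\ep$ it exceeds $\theta/2$, and then $\vf_0=r^2f$ satisfies $\vf_0>0$ and $\MM\vf_0<0$ in the stated sector. Since $\chi'\ge2$, we have $0<\chi-\vt<\pi$ there. Thus $\partial_2\vf_0=rq\sin(\vt-\chi)<0$.\qed

\section{Proof of Proposition \ref{propTest}}\label{secTest}

Here $\phi$ is again given by \eqref{phi}. For a large fixed $B$ we have $2a^{-B}\le|x|\le a^B/2$ on $D$. We multiply $\phi$ by a cut-off function equal to $1$ on $\{a^{-B}\le|x|\le a^B,\ |t|\le3\}$, so that it becomes a moderate function on $\R^{n+1}$. Then
$$P_\phi=e^{-\phi}Pe^\phi=\partial_t+\Delta+\tilde b\cdot\nabla+\tilde c$$
has real moderate coefficients. For a function $q$ we write $Jq=(q,\nabla_xq)\in\R^{n+1}$.

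\begin{lemma}\label{lemPackets}
For large $a$ and each $X_0=(x_0,t_0)\in D$ there are real $q_0,\dots,q_n\in C_0^\infty(\R^{n+1})$ such that $q_i$ is moderate and $P_\phi q_i$ is negligible, uniformly in $X_0$, and
$$|\det(Jq_0,\dots,Jq_n)(X_0)|\ge1 .$$
\end{lemma}

\begin{proof}
{\it Scales.} Let $r=|x_0|$, $\Lambda=a^{1+Nt_0}$, and
$$
m=\Lambda r^{\alpha-2},\quad\tau=\nabla\phi(X_0),\quad k^2=|\tau|^2+\phi_t(X_0),\quad\ell=(m+\mu)^{-1/2},\quad\ep=\frac1{2k\ell}.
$$
The numbers $k$ and $1/\ell$ are at most $a^C$, and $\ell\to0$ as $a\to\infty$. Since $\phi(X_0)\ge a$, we have $mr^2\ge\kappa a$. Also $k\ge|\tau|\ge\kappa mr$. Moreover $mr\ge\kappa a$, because $mr\ge mr^2$ for $r\le1$ and $mr\ge\Lambda$ for $r\ge1$. Hence
\begin{equation}\label{scales}
\ep\le\frac{\sqrt m+\sqrt\mu}{k}\le Ca^{-1/2},\qquad\frac\ell r\le Ca^{-1/2},\qquad\frac{\mu\ell}k\le2\ep .
\end{equation}
Let $\xi$ be a unit eigenvector for the largest eigenvalue of the spatial Hessian $D^2\phi(X_0)$, and let $\nu=\tau/|\tau|$. By Lemma~\ref{lemWeights}(i) and homogeneity,
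\begin{equation}\label{onedir}
2D^2\phi(\xi,\xi)\ge D^2\phi(\nu,\nu)+D^2\phi(\xi,\xi)\ge\kappa m\qquad\mbox{at }X_0 .
\end{equation}
Introduce coordinates $Y=(s,y)$ by
$$t=t_0+\frac\ell{2k}\,s,\qquad x=x_0+\ell y+\frac\ell k\,\tau s .$$
The components of $y$ are taken in an orthonormal basis whose first vector is $\xi$. Put $z=s+iy_1$, $y'=(y_2,\dots,y_n)$ and $\bar\partial=\frac12(\partial_s+i\partial_{y_1})$. We work in the ball $|Y|\le4\varrho$, where $\varrho=(\log a)^{2/3}$. This choice ensures that $e^{C\varrho}=a^{o(1)}$, while $e^{-\kappa\varrho^2}=O(a^{-M})$ for every $M$.

\smallskip
{\it The phase.} In this ball $|x-x_0|\le8\varrho\ell\le r/2$ and $\mu|t-t_0|\le1$. Therefore
$$
|\nabla_x^j\phi|\le Cmr^{2-j}\quad(j=1,2,3),\qquad\mu|\phi|\le C(k^2+\mu k\varrho\ell)\le Ck^2 .
$$
Derivatives in $Y$ are combinations of $\ell\partial_{x_j}$ and $(\ell/k)\partial_t$ with bounded constant coefficients. The latter operator acts on $\phi$ as multiplication by $\mu\ell/k$. Thus the second derivatives of $\phi$ in $Y$ are bounded by a constant times
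$$\ell^2m+\frac{\mu\ell}k\,\ell mr+\Big(\frac{\mu\ell}k\Big)^2|\phi|\le C .$$
The third derivatives carry an additional factor $\ell/r$ or $\mu\ell/k$, so they are $O(a^{-1/2})$ by \eqref{scales}. At $Y=0$, \eqref{onedir} gives
\begin{align*}
(\partial_s^2+\partial_{y_1}^2)\phi
&=\frac{\ell^2}{4k^2}\Big[\mu\phi_t+4\mu|\tau|^2+4D^2\phi(\tau,\tau)+4(|\tau|^2+\phi_t)D^2\phi(\xi,\xi)\Big]\\
&\ge\kappa\ell^2(\mu+m)=\kappa .
\end{align*}
Hence the quadratic part of the Taylor expansion of $\phi$, restricted to $y'=0$, equals $\Re(\gamma z^2)+\gamma'|z|^2$ with $|\gamma|\le C$ and $\gamma'\ge\kappa$. Let $\zeta=\tau+ik\xi$, and define
$$
S=\phi(X_0)+\zeta\cdot(x-x_0)-(\zeta\cdot\zeta)(t-t_0),\qquad\Gamma=\gamma z^2-C_0|y'|^2 .
$$
Since $-\Re(\zeta\cdot\zeta)=\phi_t(X_0)$, the function $\Re S$ is the affine part of the Taylor expansion of $\phi$. If the constant $C_0$ is large enough to absorb the terms containing $y'$, then
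\begin{equation}\label{below}
\Re(S+\Gamma)-\phi\le1-\kappa|Y|^2\qquad\mbox{for }|Y|\le4\varrho .
\end{equation}

\smallskip
{\it The amplitude.} Since $(\partial_t+\Delta)e^S=0$ and $\bar\partial\Gamma=0$, we have
$$e^{-S-\Gamma}Pe^{S+\Gamma}=\frac{2k}\ell\,\big(2\bar\partial+V+\ep\mathcal D\big),$$
where
$$
V=\frac\ell{2k}(b\cdot\zeta+\dv b-c),\qquad\mathcal D=e^{-\Gamma}(\Delta_y+\ell b\cdot\nabla_y)e^\Gamma .
$$
As $|\zeta|\le2k$, each $Y$-derivative of $V$ is bounded. The coefficients of $\mathcal D$ and their derivatives are $O(\varrho^2)$ in our ball.

Let $\sigma\in C_0^\infty(B_2)$ equal $1$ on $B_1$. Define $\mathcal TF$ by convolving $\sigma(Y/2\varrho)F$ with $1/(2\pi z)$ in the variable $z$, and then subtracting the value of the result at $Y=0$. Thus $\mathcal TF(0)=0$, and $2\bar\partial\mathcal TF=F$ for $|Y|\le2\varrho$. In the $C^j$ norms of the ball $|Y|\le4\varrho$ we have $\|\mathcal TF\|_{C^j}\le C_j\varrho\|F\|_{C^j}$. Let $p$ be one of the $n+1$ functions
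$$1,\ -iz,\ y_2,\ \dots,\ y_n,$$
all of which are annihilated by $\bar\partial$, and put
$$
E=e^{-\mathcal TV},\qquad A_0=Ep,\qquad A_{j+1}=-E\,\mathcal T(E^{-1}\mathcal DA_j).
$$
By induction $\|A_j\|_{C^l}\le e^{C_{jl}\varrho}$, with constants independent of $X_0$. So there are integers $M(a)\to\infty$ such that $\|A_j\|_{C^{M(a)}}\le a^{1/10}$ for $j\le M(a)$. The sum $A=\sum_{j\le M(a)}\ep^jA_j$ satisfies
$$(2\bar\partial+V+\ep\mathcal D)A=\ep^{M(a)+1}\mathcal DA_{M(a)}\qquad\mbox{for }|Y|\le2\varrho .$$
The $n+1$ choices of $p$ give the functions
$$q=\Re\big(e^{S+\Gamma-\phi}\sigma(Y/\varrho)A\big).$$
Each differentiation in $(x,t)$ costs at most a power of $a$, so $q$ is moderate by \eqref{below}. Every term of $P_\phi q$ either contains the factor $\ep^{M(a)+1}$ or is supported in $|Y|\ge\varrho$. By \eqref{scales} and \eqref{below}, $P_\phi q$ is negligible.

Finally, $A(0)=p(0)$, and $S+\Gamma-\phi$ vanishes at $X_0$. For $p=1$ this gives $q(X_0)=1$. For the other $p$, whose real parts are $y_1,\dots,y_n$, it gives $q(X_0)=0$ and $\nabla_xq(X_0)=\ell^{-1}(\nabla_y\Re p+o(1))$. The determinant therefore has modulus $\ell^{-n}(1+o(1))\ge1$.
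\end{proof}

\begin{proof}[Proof of Proposition \ref{propTest}]
We shall define $w$ by dividing the error by an approximate solution. The difficulty lies in the zeros of this solution. We first make its degenerate zeros scarce, then remove the error near them, and finally deal with the remaining zeros.

\smallskip
{\it Step 1.} The determinant in Lemma~\ref{lemPackets} is moderate, so its modulus is at least $1/2$ within distance $3d$ of $X_0$, where $d=a^{-C}$. Cover $D$ by at most $a^{C'}$ balls of radius $d$ with centres in $D$, and let $D_1,D_2$ be the closed $d$- and $2d$-neighbourhoods of $D$. Let $v_0$ be a linear combination of all the functions $q_i$ belonging to these centres, with independent random coefficients uniformly distributed in $[-1,1]$. Uniformly in the coefficients, $v_0$ is moderate and
$$f_0=P_\phi v_0-e^{-\phi}g_a$$
is negligible. In particular $Jv_0$ has Lipschitz constant at most $a^{C_1}$, with $C_1\ge1$.

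Let $0<\eta\le d$ and $X\in D_2$. Condition on all coefficients except the $n+1$ which belong to a centre within distance $3d$ of $X$. The bound on the determinant shows that $|Jv_0(X)|\le2\eta$ has probability at most $C\eta^{n+1}$. By Fubini's theorem we can fix the coefficients so that
$$\big|\{X\in D_2:\ |Jv_0(X)|\le2\eta\}\big|\le C\eta^{n+1}|D_2| .$$
This set contains the ball of radius $\eta a^{-C_1}$ about each point of
$$Z=\{X\in D_1:\ |Jv_0(X)|\le\eta\}.$$
Taking a maximal disjoint family of such balls, we see that $Z$ is covered by at most $a^{C_2}$ balls of radius $\eta$, where $C_2$ {\it does not depend on} $\eta$. Let $Z'$ be the projection of $Z$ on the time axis, and $I$ the open $3\eta$-neighbourhood of $Z'$. Then $|I|\le8\eta a^{C_2}$. We take for $\eta$ a fixed negative power of $a$, so small that
\begin{equation}\label{short}
|I|\,(1+\|\tilde c\|_\infty)\le1 .
\end{equation}

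\smallskip
{\it Step 2.} Let $\psi\in C_0^\infty(I)$ be moderate, with $0\le\psi\le1$ and $\psi=1$ within distance $\eta$ of $Z'$. For each component $I'$ of $I$, let $y$ be the bounded solution of the backward parabolic problem
$$P_\phi y=\psi f_0\ \ \mbox{in }\R^n\times I',\qquad y=0\ \mbox{ near the right end of }I' .$$
By \eqref{short} and the maximum principle, $|y|\le C\|f_0\|_\infty$. We extend $y$ by zero to the right of $I'$ and apply interior Schauder estimates on cylinders of size $a^{-C_j}$, on which the rescaled coefficients have bounded derivatives up to the order needed. These estimates lose only powers of $a$, so $y$ is negligible, uniformly in $I'$. Set
$$v_1=v_0-\psi y,\qquad f_1=P_\phi v_1-e^{-\phi}g_a=(1-\psi^2)f_0-\psi'y .$$
Then $f_1$ is negligible and vanishes in a neighbourhood of $Z$. On $D_1\setminus Z$ we have $|Jv_1|\ge\eta/2$ for large $a$.

\smallskip
{\it Step 3.} It follows that the function
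$$\beta=\frac{f_1}{2(v_1^2+|\nabla v_1|^2)},$$
taken to be zero near $Z$, is smooth and negligible on $D_1$. Among the terms of $P_\phi(\beta v_1^2)$, only $2\beta|\nabla v_1|^2$ lacks a factor $v_1$. Thus
$$P_\phi(\beta v_1^2)=2\beta|\nabla v_1|^2+v_1F$$
with $F$ smooth and negligible. The function $v_2=v_1(1-\beta v_1)$ therefore satisfies in $D_1$
$$
P_\phi v_2-e^{-\phi}g_a=2\beta v_1^2-v_1F=wv_2,\qquad w=\frac{2\beta v_1-F}{1-\beta v_1}.
$$
Since $\beta v_1$ is negligible, $w$ is smooth and negligible, and $v_2$ is moderate. It remains to multiply $w$ and $v=e^\phi v_2$ by a moderate cut-off function which equals $1$ near $D$ and is supported in the interior of $D_1$.
\end{proof}

\section{Proof of Proposition \ref{propCarl}}\label{secCarl}

The weight is the minimum of the smooth functions $\vf_j=\vf_0(x_1,\omega_j\cdot x')$, which are defined in $\mathcal W_j=\{x\in\mathcal W:\ \omega_j\cdot x'>-\ep x_1\}$. We first prove \eqref{carl} with $\vf_j$ in place of $\vf$, for $z$ supported in $\mathcal W_j\times(0,1)$. During this step we drop the index $j$.

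For $v=e^{-\phi}z$ we have $e^{-\phi}(z_t+\Delta z)=Sv+Av$, where
$$
Sv=\Delta v+(|\nabla\phi|^2+\phi_t)v,\qquad Av=v_t+2\nabla\phi\cdot\nabla v+(\Delta\phi)v .
$$
Integration by parts gives
$$
2(Sv,Av)=\int-4D^2\phi(\nabla v,\nabla v)-\big[4D^2\phi(\nabla\phi,\nabla\phi)+2\partial_t|\nabla\phi|^2+\phi_{tt}-\Delta^2\phi\big]v^2 .
$$
We borrow from \cite[Section 4]{LS} the use of an auxiliary multiplier $F$:
\begin{align*}
\|Sv\|^2&\ge-(Sv,Fv)-\tfrac14\|Fv\|^2\\
&=\int F|\nabla v|^2-\big[F(|\nabla\phi|^2+\phi_t)+\tfrac12\Delta F+\tfrac14F^2\big]v^2 .
\end{align*}
The largest eigenvalue of $D^2\vf_0$ is positive, because the second radial derivative is positive. It is therefore unchanged by the additional variables. Since $\MM\vf_0<0$, there is a smooth positive function $\sigma$ of $\omega_j\cdot x'/x_1$ such that
$$\lambda_{\max}(D^2\vf)+\kappa\le\sigma\le-D^2\vf(\nu,\nu)-\kappa,\qquad\nu=\nabla\vf/|\nabla\vf| .$$
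With $F=4\Lambda\sigma+2/t$ we obtain
$$\|Sv+Av\|^2\ge\int4\kappa\Lambda|\nabla v|^2+(A_3+A_2+A_1+A_0)v^2,$$
where
\begin{align*}
A_3&=-4\Lambda^3|\nabla\vf|^2\big(D^2\vf(\nu,\nu)+\sigma\big),\\
A_2&=-\big(4\Lambda\Lambda'+2\Lambda^2/t\big)|\nabla\vf|^2-4\sigma\Lambda\Lambda'\vf,\\
A_1&=-(\Lambda''+2\Lambda'/t)\,\vf,\\
A_0&=\Lambda(\Delta^2\vf-2\Delta\sigma)-F^2/4 .
\end{align*}
Since $|\nabla\vf|\ge\kappa x_1$, we have $A_3\ge\kappa\Lambda^3x_1^2$. From $\Lambda'/\Lambda=-\frac2{3t}+\frac1{1-t}$ we get
$$A_2\ge-\frac{C\Lambda^2x_1^2}{1-t}$$
and
$$
A_1=\Lambda\vf\Big(\frac2{9t^2}-\frac2{3t(1-t)}-\frac2{(1-t)^2}\Big)\ge\Lambda\vf\Big(\frac1{9t^2}-\frac3{(1-t)^2}\Big).
$$
As $x_1>1$, also $A_0\ge-C\Lambda^2-2/t^2$. For large $a$ we have $\Lambda\vf\ge18$, so the positive term in the bound for $A_1$ absorbs $2/t^2$. Because $\Lambda\ge a/(1-t)$, the other negative terms are bounded by $Ca^{-1}\Lambda^3x_1^2$, and $A_3$ absorbs them. Together with $e^{-2\phi}|\nabla z|^2\le2|\nabla v|^2+C\Lambda^2x_1^2v^2$, this proves \eqref{carl} for $\vf_j$.

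To join these inequalities, let $\psi$ be smooth, with $\psi=0$ on $(-\infty,-\frac23]$ and $\psi=1$ on $[-\frac13,\infty)$, and put
$$\psi_j(x)=\prod_i\psi\Big(\frac{(\omega_j-\omega_i)\cdot x'}{\ep x_1}\Big).$$
The first and second derivatives of $\psi_j$ are bounded in $\mathcal W$. On its support $\omega_j\cdot x'\ge\rho(x')-\frac23\ep x_1>-\ep x_1$, so the inequality for $\vf_j$ applies to $\psi_jz$ whenever $z\in C_0^\infty(Q)$. Since $\partial_2\vf_0<0$, we have $\vf_j\ge\vf$ in $\mathcal W_j$. At a point where $\omega_j\cdot x'=\rho(x')$ we have $\vf_j=\vf$, and $\psi_j=1$ nearby. Summing over $j$, we find that the left side of \eqref{carl} is at most
$$C\int_Qe^{-2\phi}\big(|z_t+\Delta z|^2+|\nabla z|^2+z^2\big)\,dx\,dt .$$
For large $a$ the last two terms are absorbed by the left side.\qed

\begin{remark}
The potentials constructed in Section~\ref{secTest} depend on time, and the packets oscillate in time unless $\xi$ is orthogonal to $\nabla\vf$. Our argument therefore does not determine the generic critical angle within the class of time-independent coefficients.
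\end{remark}

\end{document}
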